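\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[margin=2.2cm]{geometry}
\usepackage[colorlinks]{hyperref}
\allowdisplaybreaks

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\bu}{\boldsymbol{u}}
\newcommand{\bv}{\boldsymbol{v}}
\newcommand{\bw}{\boldsymbol{w}}
\newcommand{\by}{\boldsymbol{y}}
\newcommand{\bz}{\boldsymbol{z}}
\newcommand{\bh}{\boldsymbol{h}}
\newcommand{\bg}{\boldsymbol{g}}
\newcommand{\bb}{\boldsymbol{b}}
\newcommand{\bi}{\boldsymbol{i}}
\newcommand{\bH}{\boldsymbol{H}}
\newcommand{\bX}{\boldsymbol{X}}
\newcommand{\bJ}{\boldsymbol{J}}
\newcommand{\bA}{\boldsymbol{A}}
\newcommand{\bphi}{\boldsymbol{\varphi}}
\newcommand{\bpsi}{\boldsymbol{\psi}}
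\newcommand{\bet}{\boldsymbol{\eta}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\nm}[1]{\|#1\|}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\wick}[1]{{:}\,#1\,{:}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Law}{Law}

\begin{document}

\title[The Landau--Lifshitz--Bloch equation with thermal noise]{The stochastic Landau--Lifshitz--Bloch equation with thermal noise: Well-posedness in the critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Landau--Lifshitz--Baryakhtar (LLBar) equation and its second-order limit, the Landau--Lifshitz--Bloch (LLB) equation, describe a ferromagnet at high temperature. The fluctuation--dissipation relation requires the LLB equation to be driven by space-time white noise. In two dimensions this gives a quasilinear singular SPDE which is critical for scaling. We prove that on the torus this equation has a global energy solution, unique in law, for every initial law with bounded density with respect to the $O(3)$ $\Phi^4_2$ measure. There is no smallness assumption, the coupling is not sent to zero, and only the mass is renormalised. The solution is a Markov process which converges to the Gibbs measure and which is non-reversible whenever precession is present. It is the limit of the Faedo--Galerkin approximations, and of the solutions of the LLBar equation with thermal noise as the exchange relaxation parameter vanishes.
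\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

Singular stochastic partial differential equations (SPDEs) have a general solution theory when they are subcritical, that is, when the nonlinearity is negligible on small scales \cite{GIP15,Hai14}. This theory includes quasilinear equations \cite{GH19,OW19}. Much less is known at the critical dimension, where most constructions let the coupling constant tend to zero together with the regularisation. The resulting limits are Gaussian for the anisotropic KPZ and Burgers equations \cite{CET23,CGT24}, and non-Gaussian for the stochastic heat and KPZ equations in a critical window \cite{Ber26,CSZ23}.

This paper treats a critical equation from ferromagnetism at fixed coupling. The magnetisation $\bu(t,x)\in\R^3$ of a thin film, modelled by the torus $\T^2$, satisfies
\begin{subequations}\label{equ:main}
\begin{align}
\mathrm{d}\bu&=\big(\lambda_r\bH-\lambda_e\Delta\bH-\gamma\,\bu\times\bH\big)\dd t+\sqrt{2(\lambda_r-\lambda_e\Delta)}\dd W,\\
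\bH&=\Delta\bu+\kappa_1\bu-\kappa_2\wick{|\bu|^2\bu},
\end{align}
\end{subequations}
where $W$ is a cylindrical Wiener process on $L^2(\T^2;\R^3)$ and the colons denote Wick ordering. Since the last two terms of $\bH$ are parallel to $\bu$, the precession term is $\bu\times\Delta\bu$. For $\lambda_e>0$ this is the Landau--Lifshitz--Baryakhtar (LLBar) equation. Our main concern is the case $\lambda_e=0$, which is the Landau--Lifshitz--Bloch (LLB) equation in the isotropic form studied in \cite{BGL20}. Its leading part is
\begin{equation}\label{equ:leading}
\partial_t\bu=\lambda_r\Delta\bu-\gamma\,\bu\times\Delta\bu+\sqrt{2\lambda_r}\,\xi,
\end{equation}
with $\xi$ a space-time white noise. On $\R^2$, equation \eqref{equ:leading} is formally invariant under $\bu(t,x)\mapsto\bu(L^2t,Lx)$. The field $\bu$ is logarithmically correlated, so the coefficient in front of the Laplacian is only a distribution.

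The subcritical theories therefore do not apply. We work with energy solutions, introduced in \cite{GoJ14,GuJ13} and shown to be unique by generator methods in \cite{GuP20}. The closest result known to us is due to Gr\"afner, Perkowski and Popat \cite{GPP24}, who build on work of Gr\"afner and cover some critical equations. They assume a Gaussian invariant measure, and an estimate which makes the antisymmetric part of the generator bounded, on each Wiener chaos, from the Dirichlet space to its dual. Neither assumption holds here. The Gibbs measure is the $O(3)$ $\Phi^4_2$ measure. Even if it is replaced by the free field, the squared dual norm of $\bu\times\Delta\bu$ tested against a normalised Fourier mode of frequency $k$ is comparable to
\[
\sum_{p+q=k}\frac{(|p|^2-|q|^2)^2}{(1+|p|^2)(1+|q|^2)(2+|p|^2+|q|^2)}\ \ge\ c\log|k| ,
\]
while the Dirichlet norm of that mode is constant. We know of no earlier well-posedness theorem for a quasilinear singular SPDE in its critical dimension.

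Our proof starts from the fact that the generator of \eqref{equ:main} is a divergence-form operator in infinitely many variables, whose coefficient has the skew-symmetric part $\gamma\,\bu\times{}$. In finite dimensions, Zhikov \cite{Zhi04} showed that an unbounded skew-symmetric part can destroy uniqueness, and gave conditions under which the energy identity restores it. Related results for stochastic differential equations are in \cite{GrP24}. Following this point of view, we test the resolvent equation against a localised conditional expectation of its own solution, given the Fourier modes $|k|\le 2^j$. The skew-symmetric part produces a flux through frequency $2^j$, which we control as follows. Modes far above $2^j$ contribute little, because $\bu\times\Delta\bu$ is a divergence. The low modes have supremum norm $O(j)$, but at this size they couple only neighbouring dyadic shells. The flux is thus governed by $j$ times the Dirichlet energy of the shells near $2^j$. These energies are summable and $\sum_j1/j=\infty$, so the flux vanishes along a subsequence. The quartic interaction does not disturb this borderline argument, because it is invariant under local rotations of $\bu$ and is nearly determined by the low modes.

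We turn to the physical background. The LLB and LLBar equations were proposed by Garanin \cite{Gar97} and Baryakhtar \cite{Bar84} for temperatures at which the length of the magnetisation is not conserved, as in heat-assisted magnetic recording. The constants $\lambda_r$ and $\lambda_e$ are the relativistic and exchange damping parameters, $\gamma$ is the gyromagnetic ratio, and $\kappa_1$ changes sign at the mean-field Curie temperature. A thermal noise should reproduce the Boltzmann distribution; see \cite{Eva12}. For the damping operator $\lambda_r-\lambda_e\Delta$, the fluctuation--dissipation relation then prescribes the noise in \eqref{equ:main}. Simulations with such a noise depend on the mesh unless the parameters are renormalised \cite{GK03}. Theorem~\ref{the:limit} shows that, for the spectral discretisation of \eqref{equ:main}, a logarithmic shift of $\kappa_1$ is enough. The damping and the gyromagnetic ratio need no renormalisation.

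The mathematical literature on these two equations concerns spatially regular noise. Brze\'zniak, Goldys and Le \cite{BGL20} proved pathwise uniqueness and existence of invariant measures for the LLB equation in dimensions one and two. Goldys, Soenjaya and Tran \cite{GST24} constructed strong solutions and invariant measures for the LLBar equation in dimensions up to three, and studied the limit $\lambda_e\to0$ in dimensions one and two. Their paper is our starting point. Further results are in \cite{But26,LX26,XZL26}; in \cite{But26} the word critical refers to the initial data. When $\gamma=\lambda_e=0$, equation \eqref{equ:main} is the vector form of the dynamical $\Phi^4_2$ model \cite{AR91,DD03}. Uniqueness questions for the generator of the scalar model are studied in \cite{Nag26,RZZ17}.

We prove the following, for all $\lambda_e\ge0$ and all $\gamma\in\R$:
\begin{enumerate}[(i)]
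\item existence of a global energy solution (Theorem~\ref{the:exist}),
\item uniqueness in law and the Markov property (Theorem~\ref{the:unique}),
\item invariance of the Gibbs measure, convergence to it, and survival of the precession term (Theorem~\ref{the:invariant}),
\item convergence of the Faedo--Galerkin approximations, and convergence of the LLBar equation to the LLB equation as $\lambda_e\to0$ (Theorem~\ref{the:limit}).
\end{enumerate}
The initial law is always absolutely continuous with respect to the Gibbs measure. We do not prove pathwise uniqueness, and we do not treat the supercritical three-dimensional LLB equation.

\section{Preliminaries}

\subsection{Notations}
Let $\T^2=(\R/2\pi\mathbb{Z})^2$, and let $\LL^p$ and $\HH^s$ be the Lebesgue and Sobolev spaces of $\R^3$-valued functions on $\T^2$. We write $\ip{\cdot}{\cdot}$ and $\nm{\cdot}$ for the scalar product and norm of $\LL^2$, and $\nm{\cdot}_\infty$ for the supremum norm. The state space is $\mathbb{X}=\HH^{-5}$ and the path space is $\mathcal{X}=C([0,\infty);\mathbb{X})$. Put
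\[
Q=I-\Delta,\qquad \Lambda=\lambda_r-\lambda_e\Delta .
\]
Let $\V_N$ be the space of real trigonometric polynomials with frequencies $|k|\le N$, and $\Pi_N$ the orthogonal projection onto it. We write $\bu_N=\Pi_N\bu$, $\Pi_N^\perp=I-\Pi_N$ and $\Pi_{N,M}=\Pi_M-\Pi_N$. The cut-offs $N,M,n$ are integers not smaller than $2$.

A \emph{cylinder function of level $N$} is a smooth function of $\bu_N$ whose derivatives of all orders grow at most polynomially. Its $\LL^2$-gradient is denoted by $DF$. A \emph{cylinder field of level $N$} is a $\V_N$-valued map $\bX$ whose components are such functions, and $\dv\bX$ is its divergence as a vector field on $\V_N$. When a process $\bu$ is fixed, $\int_s^t\Phi\dd r$ stands for $\int_s^t\Phi(\bu(r))\dd r$. Constants $C,c>0$ may change from line to line and never depend on the cut-offs.

\subsection{Assumptions}
Throughout, $\lambda_r>0$, $\lambda_e\ge0$, $\kappa_2>0$ and $\gamma,\kappa_1\in\R$. The temperature and the exchange constant have been set to one by rescaling $\bu$ and the other coefficients.

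Let $\mu_0$ be the centred Gaussian measure on $\mathbb{X}$ with covariance $Q^{-1}$, and $\E_0$ its expectation. Each component of $\bu_N(x)$ has variance $c_N=(2\pi)^{-2}\sum_{|k|\le N}(1+|k|^2)^{-1}\le C\log N$. For $z\in\R^3$ define
\[
U_N(z)=\frac{\kappa_2}{4}\big(|z|^4-10c_N|z|^2+15c_N^2\big)-\frac{\kappa_1+1}{2}\big(|z|^2-3c_N\big),
\]
and set
\[
V_N=\int_{\T^2}U_N(\bu_N)\dd x,\qquad
\bb_N=\nabla U_N(\bu_N)=\big(\kappa_2|\bu_N|^2-5\kappa_2c_N-\kappa_1-1\big)\bu_N .
\]
By Lemmas~\ref{lem:wick} and~\ref{lem:nelson} below, $V_N$, $e^{-V_N}$ and the Fourier coefficients of $\bb_N$ converge in every $L^p(\mu_0)$, $p<\infty$. We denote the limits by $V=V_\infty$, $e^{-V}$ and $\bb=\bb_\infty$. For $n\le\infty$ let
\[
\mu_n=\rho^{(n)}\mu_0,\qquad \rho^{(n)}=Z_n^{-1}e^{-V_n},\qquad Z_n=\E_0e^{-V_n}.
\]
The Gibbs measure is $\mu=\mu_\infty$, its density is $\rho=\rho^{(\infty)}$, and the effective field is $\bH=-Q\bu-\bb$. For a cylinder field $\bX$ of level at most $n$, put
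\[
\delta_n\bX=\ip{Q\bu+\bb_n}{\bX}-\dv\bX,\qquad \delta=\delta_\infty .
\]
For every cylinder function $F$,
\begin{equation}\label{equ:ibp}
\E_{\mu_n}[F\,\delta_n\bX]=\E_{\mu_n}\ip{DF}{\bX}.
\end{equation}
This is integration by parts for finite $n$, and follows for $n=\infty$ by passing to the limit.

\subsection{Formulations and main results}
For a trigonometric polynomial $\bh$, possibly depending on $\bu$, the truncated precession term is
\[
a_M(\bh)=\ip{\bu_M\times\Delta\bu_M}{\bh}.
\]

\begin{definition}\label{def:sol}
An \emph{energy solution} of \eqref{equ:main} consists of a filtered probability space $(\Omega,\mathscr{G},(\mathscr{G}_t),\PP)$, a cylindrical $(\mathscr{G}_t)$-Wiener process $W$ on $\LL^2$, and an adapted process $\bu$ with paths in $\mathcal{X}$, such that for some $C_0<\infty$:
\begin{enumerate}[(1)]
\item $\Law(\bu(t))\le C_0\,\mu$ for all $t\ge0$;
\item for every cylinder field $\bX$ and all $0\le s\le t$,
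\begin{equation}\label{equ:energy}
\E\sup_{\tau\in[s,t]}\Big|\int_s^\tau\delta\bX\dd r\Big|^2\le C_0(t-s)\,\E_\mu\nm{\Lambda^{-1/2}\bX}^2;
\end{equation}
\item for every trigonometric polynomial $\bphi$, almost surely for all $t\geq 0$,
\begin{equation}\label{equ:weak}
\ip{\bu(t)-\bu(0)}{\bphi}=\int_0^t\ip{\bH}{\Lambda\bphi}\dd r-\gamma\lim_{M\to\infty}\int_0^ta_M(\bphi)\dd r+\sqrt2\,\ip{W(t)}{\Lambda^{1/2}\bphi}.
\end{equation}
\end{enumerate}
\end{definition}

Conditions (1) and (2) imply that the limit in \eqref{equ:weak} exists in $L^2(\Omega;C[0,T])$ for every $T$; see Lemma~\ref{lem:time}. Condition (2) is the usual energy estimate of the theory, imposed only on divergences.

\begin{theorem}\label{the:exist}
For every probability measure $\nu$ with bounded density with respect to $\mu$, there is an energy solution with initial law $\nu$. For $\nu=\mu$ there is a stationary one.
\end{theorem}

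\begin{theorem}\label{the:unique}
Two energy solutions with the same initial law have the same law on $\mathcal{X}$. There is a Markov semigroup $\{P_t\}_{t\ge0}$ on $L^\infty(\mu)$ such that every energy solution is a Markov process with this transition semigroup.
\end{theorem}

Let $\PP_\mu$ be the law of the stationary solution. For any probability measure $\nu=f\mu$, we define $\PP_\nu=f(\bu(0))\,\PP_\mu$. For bounded $f$, this is the law of the energy solution started from $\nu$. Conditioning $\PP_\mu$ on $\bu(0)$ defines the dynamics for $\mu$-almost every initial state.

\begin{theorem}\label{the:invariant}
The measure $\mu$ is invariant, and the following hold.
\begin{enumerate}[(1)]
\item For every $\nu=f\mu$, the law of $\bu(t)$ under $\PP_\nu$ converges to $\mu$ in total variation. For $t\ge2$ the distance is at most $C\nm{f}_{L^2(\mu)}(\log t)^{-1/2}$, with $C$ independent of $\gamma$ and $\lambda_e$.
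\item Under $\PP_\mu$, for every cylinder function $\Phi$ and trigonometric polynomial $\bphi$,
\begin{equation}\label{equ:short}
\lim_{t\to0^+}\frac1t\,\E\big[\Phi(\bu(0))\ip{\bu(t)-\bu(0)}{\bphi}\big]=-\E_\mu\ip{\Lambda\bphi+\gamma\,\bu\times\bphi}{D\Phi}.
\end{equation}
Different values of $\gamma$ give different laws $\PP_\mu$, and $\PP_\mu$ is reversible only if $\gamma=0$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{the:limit}
Let $\nu\ll\mu$ be a probability measure. Write $\PP_\nu^{\lambda_e}$ for $\PP_\nu$, and let $\PP_\nu^{n,\varepsilon}$ be the law of the Faedo--Galerkin solution \eqref{equ:galerkin} with $\varepsilon\ge0$ in place of $\lambda_e$ and initial law $\nu\circ\Pi_n^{-1}$.
\begin{enumerate}[(1)]
\item If $n\to\infty$ and $\varepsilon\to\lambda_e$, at any relative rate, then $\PP_\nu^{n,\varepsilon}\to\PP_\nu^{\lambda_e}$ weakly on $\mathcal{X}$.
\item As $\lambda_e\to0^+$, the LLBar laws $\PP_\nu^{\lambda_e}$ converge weakly on $\mathcal{X}$ to the LLB law $\PP_\nu^0$.
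\end{enumerate}
\end{theorem}

\subsection{Auxiliary facts}
Let $\E_0^N$ and $\E_\mu^N$ denote conditional expectation given $\bu_N$, under $\mu_0$ and $\mu$ respectively. For $2\le p<\infty$ put
\[
[Y]_{p,N}=\big(\E_0^N|Y|^p\big)^{1/p},\qquad m_N=\log N+\nm{\bu_N}_\infty .
\]
We use two standard Gaussian inequalities. A polynomial $Y$ of degree at most four in Gaussian variables satisfies $\nm{Y}_{L^p}\le(p-1)^2\nm{Y}_{L^2}$ \cite{Jan97}. If $\bw$ is a finite-dimensional centred Gaussian vector with nondegenerate covariance $\Sigma$, and $f$ belongs to the Sobolev space $W^{1,1}$ of its law, then \cite{Pis86}
\begin{equation}\label{equ:pisier}
\E|f(\bw)-\E f(\bw)|\le\sqrt{\pi/2}\;\E\nm{\Sigma^{1/2}Df(\bw)}.
\end{equation}

\begin{lemma}\label{lem:gauss}
Let $\bw$ be $\bu_M$ or $\Pi_{N,M}\bu$, and let $\sigma^2=\E_0|\bw(x)|^2$. For $t>0$ and $\bh\in\LL^2$,
\begin{equation}\label{equ:gauss}
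\mu_0(\nm{\bw}_\infty>t)\le CM^2e^{-ct^2/\sigma^2},\qquad \E_0\nm{\bw\times\bh}^p\le C_p\,\sigma^p\nm{\bh}^p .
\end{equation}
We always have $\sigma^2\le C\log M$. Moreover, $\sigma^2\le C\log(2M/N)$ for $\bw=\Pi_{N,M}\bu$, and $\sigma^2\le CN/M$ for $\bw=\Pi_{M-N,M}\bu$ with $M\ge2N$. In particular, for $M\ge N$,
\begin{equation}\label{equ:m}
\nm{m_M}_{L^p(\mu_0)}\le C_p\log M,\qquad [m_M]_{p,N}\le C_p(m_N+\log M).
\end{equation}
\end{lemma}

\begin{proof}
By Bernstein's inequality, $\nm{\bw}_\infty$ is at most twice the maximum of $|\bw|$ over a grid of $CM^2$ points. A union bound gives the first inequality in \eqref{equ:gauss}, and Minkowski's inequality gives the second. The variance bounds follow by summing $(1+|k|^2)^{-1}$ over the relevant frequencies. Finally, \eqref{equ:m} follows from the tail bound and the independence of $\bu_N$ and $\Pi_{N,M}\bu$.
\end{proof}

\begin{lemma}\label{lem:wick}
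The limits $V$ and $\bb$ exist. For $N\le M\le\infty$ we have $\E_0^NV_M=V_N$ and, for every $\V_N$-valued function $\bpsi$ of $\bu_N$,
\begin{align}
[V_M-V_N]_{p,N}&\le C_pN^{-1}m_N^4,\label{equ:W1}\\
[\ip{\bb_M-\bb_N}{\bpsi}]_{p,N}&\le C_pN^{-1}m_N^4\nm{\bpsi},\label{equ:W2}\\
[\nm{\Pi_N\bb_M}]_{p,N}&\le C_p\,m_N^4.\label{equ:W3}
\end{align}
\end{lemma}

\begin{proof}
Let $M<\infty$ and $\bw=\Pi_{N,M}\bu$. The polynomial $U_M$ is obtained from $U_N$ by applying $\exp(-\frac12(c_M-c_N)\Delta_z)$. Taylor's formula therefore gives
\[
U_M(\bu_M)=\sum_{|\alpha|\le4}\frac1{\alpha!}\,\partial^\alpha U_N(\bu_N)\wick{\bw^\alpha},
\]
and the same formula holds for $\nabla U_M$. Here $\wick{\bw^\alpha}$ is a Wick monomial, centred if $\alpha\neq0$, and all derivatives of $U_N$ at $\bu_N(x)$ are bounded by $Cm_N^4$.

Let $\mathcal{K}$ be the covariance kernel of one component of $\bw$. For $r=|\alpha|\ge1$ and $f\in L^2(\T^2)$,
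\[
\E_0\Big|\int f\wick{\bw^\alpha}\dd x\Big|^2=\alpha!\iint f(x)f(y)\mathcal{K}(x-y)^r\dd x\dd y\le C\nm{f}^2\,\nm{\widehat{\mathcal{K}}}_{\ell^{r/(r-1)}}^r\le CN^{-2}\nm{f}^2,
\]
by Young's convolution inequality and $|\widehat{\mathcal{K}}(k)|\le C|k|^{-2}\mathbf{1}_{|k|>N}$. This proves \eqref{equ:W1} and \eqref{equ:W2} for $p=2$, hence for all $p$. Summing \eqref{equ:W2} over an orthonormal basis of $\V_N$, which has at most $CN^2$ elements, and using $\nm{\bb_N}\le Cm_N^3$, we get \eqref{equ:W3}. By \eqref{equ:m}, the sequences $V_M$ and $\ip{\bb_M}{\bphi}$ are Cauchy in $L^p(\mu_0)$. The bounds extend to $M=\infty$ by Fatou's lemma.
\end{proof}

The next lemma is Nelson's estimate (see \cite{Sim74}) together with a conditional version of it.

\begin{lemma}\label{lem:nelson}
We have $1\le Z_n\le C$, and $\rho^{(n)}\to\rho$ in $L^p(\mu_0)$ for every $p<\infty$. Let $\rho_N=\E_0^N\rho$. For every $K'$ there is $C$ such that, on the event $\{m_N\le K'\log N\}$,
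\begin{equation}\label{equ:compare}
\E_\mu^N|Y|\le C\,[Y]_{2,N}\quad\text{for all measurable }Y,\qquad \rho_N\le Ce^{-V_N}.
\end{equation}
The lower bound $\rho_N\ge Z_\infty^{-1}e^{-V_N}$ holds almost everywhere.
\end{lemma}

\begin{proof}
Fix $\bu_N$ in the given event and let $M\ge N$. By \eqref{equ:W1} and \eqref{equ:m}, $[V-V_M]_{2,N}\le CM^{-1/2}$. The moment inequality for polynomials, with $p$ of order $M^{1/4}$, shows that $|V-V_M|>1$ has conditional probability at most $C\exp(-cM^{1/4})$. Also $V_M\ge-C(\log M)^2$ and $V_N\le C(\log N)^4$, so $V_M-V_N\ge-A(\log M)^4$ for some $A>0$.

Given $t\ge2$, let $M\ge N$ be the largest integer with $A(\log M)^4\le t-1$, or $M=N$ if there is none. In both cases $V_M-V_N\ge-(t-1)$ and $A(\log(M+1))^4>t-1$. Hence
\[
\mu_0\big(V-V_N<-t\,\big|\,\bu_N\big)\le C\exp\big(-c\exp(ct^{1/4})\big),
\]
and so $\E_0^Ne^{-2(V-V_N)}\le C$. Jensen's inequality gives the lower bound on $\rho_N$, and thus $\rho/\rho_N\le e^{-(V-V_N)}$. Now \eqref{equ:compare} follows from the Cauchy--Schwarz inequality.

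The same argument without conditioning, and with $V_N$ replaced by $0$, gives $\E_0e^{-pV}<\infty$. By Jensen's inequality, $1\le\E_0e^{-pV_n}\le\E_0e^{-pV}$, and the remaining claims follow from Vitali's theorem.
\end{proof}

In particular, $\nm{Y}_{L^p(\mu_n)}\le C\nm{Y}_{L^{2p}(\mu_0)}$ uniformly in $n\le\infty$. We use this without further comment. The next lemma contains the cancellations in the precession term.

\begin{lemma}\label{lem:prec}
Let $\bh$ be a cylinder field of level $N$, and let $M$ be finite with $2N\le M\le n\le\infty$.
\begin{enumerate}[(1)]
\item If $\bh$ is constant, then $\nm{a_M(\bh)}_{L^p(\mu_0)}\le C_p\sqrt{\log M}\,\nm{\nabla\bh}$.
\item Suppose that $\bh=DF$, and let $\bJ_M=\Pi_M(\bu_M\times\bh)$ and $R_{M,n}=\ip{\bJ_M}{\bb_n}$. Then $\dv\bJ_M=0$ and
\begin{equation}\label{equ:P1}
a_M(\bh)=\delta_n\bJ_M-R_{M,n},\qquad [R_{M,n}]_{p,N}\le C_p(N/M)^{1/2}(m_N+\log M)^5\nm{\bh}.
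\end{equation}
\item If $M\le M'\le\min(2M,n)$, there is a cylinder field $\bX$ of level $M'$ such that
\begin{gather}
a_{M'}(\bh)-a_M(\bh)=\delta_n\bX-\ip{\bX}{\bb_n},\label{equ:P2}\\
[\nm{\bX}]_{p,N}\le C_p\frac NM\nm{\bh},\qquad [\ip{\bX}{\bb_n}]_{p,N}\le C_p\frac NM(m_N+\log M)^4\nm{\bh}.\label{equ:P3}
\end{gather}
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $a_M(\bh)=-\sum_i\ip{\bu_M\times\partial_i\bu_M}{\partial_i\bh}$. This is a finite sum of terms $\int f\,u^a_M\,\partial_iu^b_M$ with $a\ne b$ and $\nm{f}\le\nm{\nabla\bh}$. The components $u^a$ and $u^b$ are independent, so the variance of such a term is at most $\E_0\nm{fu_M^a}^2=c_M\nm{f}^2$.

(2) The operator $B\bv=\bv\times\bh$ is skew-adjoint on $\LL^2$. The derivative of $\bJ_M$ on $\V_M$ is the sum of $\Pi_MB\Pi_M$ and the product of the skew-adjoint operator $\Pi_M(\bu_M\times\cdot)$ with the symmetric operator $D^2F$. Both have trace zero, so $\dv\bJ_M=0$. Since
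\begin{equation}\label{equ:aB}
a_M(\bh)=\ip{\Pi_MB\Pi_M\bu}{Q\bu}=\ip{\bJ_M}{Q\bu},
\end{equation}
the identity in \eqref{equ:P1} follows. Next, $\bb_M$ is pointwise parallel to $\bu_M$, so $\ip{\bu_M\times\bh}{\bb_M}=0$. Moreover, $\bu_{M-N}\times\bh\in\V_M$. Therefore
\[
R_{M,n}=\ip{\bJ_M}{\bb_n-\bb_M}-\ip{\Pi_M^\perp(\Pi_{M-N,M}\bu\times\bh)}{\bb_M}.
\]
Given $\bu_M$, the first term has $L^p$-norm at most $C_pM^{-1}m_M^5\nm{\bh}$ by \eqref{equ:W2}. The second is bounded by $Cm_M^3\nm{\Pi_{M-N,M}\bu\times\bh}$. The estimate now follows from Lemma~\ref{lem:gauss} and H\"older's inequality.

(3) Let $S=\Pi_{M'}B\Pi_{M'}-\Pi_MB\Pi_M$, which is skew-adjoint, and set
\[
\bX=\tfrac12\big(S-Q^{-1}SQ\big)\bu .
\]
By \eqref{equ:aB}, $\ip{\bX}{Q\bu}=\ip{S\bu}{Q\bu}=a_{M'}(\bh)-a_M(\bh)$. In Fourier variables,
\[
\widehat{\bX}(k)=\frac12\sum_{q\,:\,M<\max(|k|,|q|)\le M'}\Big(1-\frac{1+|q|^2}{1+|k|^2}\Big)\,\widehat{\bu}(q)\times\widehat{\bh}(k-q).
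\]
Only $|k-q|\le N$ contributes. Hence $M-N<|k|,|q|\le2M$, and the bracket is $O(N/M)$. In particular $\bX$ is orthogonal to $\V_N$, while $\bh$ depends only on $\bu_N$. It follows that $\dv\bX=\frac12\tr(S-Q^{-1}SQ)=0$, which proves \eqref{equ:P2}. Given $\bu_N$, the field $\bX$ is Gaussian and
\[
\E_0^N\nm{\bX}^2\le C(N/M)^2\nm{\bh}^2\sum_{M/2<|q|\le2M}|q|^{-2}\le C(N/M)^2\nm{\bh}^2 .
\]
This gives the first bound in \eqref{equ:P3}. The second follows from $|\ip{\bX}{\bb_n}|\le\nm{\bX}\nm{\Pi_{M'}\bb_n}$, \eqref{equ:W3} and \eqref{equ:m}.
\end{proof}

\begin{lemma}\label{lem:time}
Let $n\le\infty$. Suppose that a process $\bu$ satisfies conditions (1) and (2) of Definition~\ref{def:sol} with $\mu_n,\delta_n$ in place of $\mu,\delta$, restricted to functions and fields of level $n$ if $n<\infty$. Let $\bh$ be a cylinder field of level $N$, and let $M,M'$ be finite with $2N\le M\le M'\le n$. Then
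\begin{equation}\label{equ:time}
\Big\|\sup_{\tau\in[s,t]}\Big|\int_s^\tau\big(a_{M'}(\bh)-a_M(\bh)\big)\dd r\Big|\Big\|_{L^2(\Omega)}\le C\big(\sqrt{t-s}+t-s\big)\frac NM(\log M)^4\big(\E_0\nm{\bh}^8\big)^{1/8},
\end{equation}
where $C$ depends on $C_0$ but not on $n$ or $\lambda_e$.
\end{lemma}

\begin{proof}
If $M'\le2M$, use \eqref{equ:P2}. Bound $\int\delta_n\bX$ by condition (2) and $\int\ip{\bX}{\bb_n}$ by condition (1), and then apply \eqref{equ:P3} and \eqref{equ:m}. The general case follows by summing over dyadic steps.
\end{proof}

\section{Faedo--Galerkin Approximation}

We use the scheme of \cite{GST24}, with thermal noise and a shifted value of $\kappa_1$. It is the following equation in $\V_n$:
\begin{equation}\label{equ:galerkin}
\begin{aligned}
\mathrm{d}\bu&=\big(\Lambda\bH_n-\gamma\,\Pi_n(\bu\times\bH_n)\big)\dd t+\sqrt{2\Lambda}\,\Pi_n\dd W,\\
\bH_n&=\Delta\bu+(\kappa_1+5\kappa_2c_n)\bu-\kappa_2\Pi_n(|\bu|^2\bu)=-Q\bu-\Pi_n\bb_n .
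\end{aligned}
\end{equation}
In this section we identify $\mu_n$ with its marginal on $\V_n$. Its Lebesgue density is proportional to $e^{-\mathscr{E}_n}$, where $\mathscr{E}_n=\frac12\ip{Q\bu}{\bu}+V_n$ and $\bH_n=-D\mathscr{E}_n$.

\begin{proposition}\label{pro:galerkin}
Equation \eqref{equ:galerkin} has a unique global solution, and $\mu_n$ is invariant. The time reversal of the stationary solution has the law of the stationary solution with $-\gamma$ in place of $\gamma$.
\end{proposition}

\begin{proof}
The generator is $\mathcal{L}_n^\gamma=\mathcal{S}_n+\gamma\mathcal{A}_n$, where
\[
\mathcal{S}_nF=-\delta_n(\Lambda DF),\qquad \mathcal{A}_nF=-\ip{\bu\times\bH_n}{DF}=-\delta_n\big(\Pi_n(\bu\times DF)\big).
\]
The last equality uses $\dv\Pi_n(\bu\times DF)=0$, which is proved as in Lemma~\ref{lem:prec}(2). We have $\mathcal{A}_n\mathscr{E}_n=0$ and
\[
\mathcal{S}_n\mathscr{E}_n\le\tr(\Lambda D^2\mathscr{E}_n)\le C_n(1+\mathscr{E}_n-\inf\mathscr{E}_n).
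\]
The coefficients are smooth and $\mathscr{E}_n$ is coercive, so the solution is unique and does not explode.

By \eqref{equ:ibp}, $\mathcal{L}_n^\gamma$ and $\mathcal{L}_n^{-\gamma}$ are formal adjoints in $L^2(\mu_n)$. The two diffusions, killed on leaving a ball, therefore have adjoint semigroups. Letting the radius tend to infinity shows that the full semigroups are adjoint. Both preserve constants, and the remaining claims follow.
\end{proof}

The next estimate is the inequality of Kipnis and Varadhan \cite{KV86}. We prove it by the forward--backward martingale argument of Lyons and Zheng \cite{LZ88}, as in \cite{GuJ13}.

\begin{proposition}\label{pro:KV}
There is an absolute constant $C$ such that the stationary solution of \eqref{equ:galerkin} satisfies, for every cylinder field $\bX$ of level $n$,
\[
\E\sup_{t\le T}\Big|\int_0^t\delta_n\bX\dd r\Big|^2\le CT\,\E_{\mu_n}\nm{\Lambda^{-1/2}\bX}^2 .
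\]
\end{proposition}

\begin{proof}
Let $F\in C_c^\infty(\V_n)$. Let $\mathcal{M}$ and $\widehat{\mathcal{M}}$ be the martingales in It\^o's formula for $F(\bu(t))$ and $F(\bu(T-t))$. By Proposition~\ref{pro:galerkin},
\[
-2\int_0^t\mathcal{S}_nF\dd r=\mathcal{M}(t)+\widehat{\mathcal{M}}(T)-\widehat{\mathcal{M}}(T-t).
\]
Doob's inequality gives $\E\sup_{t\le T}|\int_0^t\mathcal{S}_nF\dd r|^2\le CT\,\E_{\mu_n}\nm{\Lambda^{1/2}DF}^2$. A Laplacian with smooth positive weight on Euclidean space is essentially self-adjoint on $C_c^\infty$ \cite{Gri09}. The bound therefore extends to the domain of the self-adjoint closure of $\mathcal{S}_n$.

Take $F_\epsilon=(\epsilon-\mathcal{S}_n)^{-1}\delta_n\bX$. By \eqref{equ:ibp},
\[
\epsilon\,\E_{\mu_n}F_\epsilon^2+\E_{\mu_n}\nm{\Lambda^{1/2}DF_\epsilon}^2=\E_{\mu_n}\ip{\bX}{DF_\epsilon}.
\]
So the left-hand side is at most $\E_{\mu_n}\nm{\Lambda^{-1/2}\bX}^2$, and $\epsilon F_\epsilon\to0$ in $L^2(\mu_n)$ as $\epsilon\to0$. Since $\delta_n\bX=\epsilon F_\epsilon-\mathcal{S}_nF_\epsilon$, the result follows.
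\end{proof}

Thus Lemma~\ref{lem:time} applies to the stationary solution, uniformly in $n$. For $\bphi\in\V_N$ and $n\ge2N$, Lemma~\ref{lem:prec}(2) with $\bh=\bphi$ puts \eqref{equ:galerkin} in the form
\begin{equation}\label{equ:galweak}
\ip{\bu(t)-\bu(0)}{\bphi}=-\int_0^t\big(\delta_n(\Lambda\bphi)+\gamma\,a_n(\bphi)+\gamma R_{n,n}\big)\dd r+\sqrt2\,\ip{W(t)}{\Lambda^{1/2}\bphi}.
\end{equation}

\begin{proposition}\label{pro:tight}
The laws of the stationary solutions of \eqref{equ:galerkin}, for $n\ge2$ and $\lambda_e$ in a bounded set, are tight on $\mathcal{X}$. Uniformly in these parameters, for every trigonometric polynomial $\bphi$,
\begin{equation}\label{equ:incr}
\nm{\ip{\bu(t)-\bu(s)}{\bphi}}_{L^2(\Omega)}\le C_{\bphi}\,|t-s|^{1/2},\qquad |t-s|\le1 .
\end{equation}
\end{proposition}

\begin{proof}
Let $\bz(t)$ be the time integral of the drift in \eqref{equ:galerkin}. Let $\bphi\in\V_n$ be a normalised real Fourier mode of frequency $k$, and put $N=\max(2,\lceil|k|\rceil)$. We claim that, for $0<\tau=t-s\le1$,
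\begin{equation}\label{equ:drift}
\nm{\ip{\bz(t)-\bz(s)}{\bphi}}_{L^2(\Omega)}\le CN^3\tau^{3/4}.
\end{equation}
By \eqref{equ:W3}, the term $\ip{\bH_n}{\Lambda\bphi}$ has $L^2(\mu_n)$-norm at most $CN^3$. If $n<2N$, so does $\ip{\bu\times\bH_n}{\bphi}$, because it is bounded by $Cn^2m_n^2+Cm_n^4$. If $n\ge2N$, so does $R_{n,n}$, by \eqref{equ:P1}, and only $\int a_n(\bphi)$ remains. Put $M=\min(n,\lceil2N/\tau\rceil)$. Lemmas~\ref{lem:prec}(1) and~\ref{lem:time} give
\[
\Big\|\int_s^ta_n(\bphi)\dd r\Big\|_{L^2(\Omega)}\le C\tau N\sqrt{\log(3N/\tau)}+C\tau^{3/2}\big(\log(3N/\tau)\big)^4,
\]
which proves \eqref{equ:drift} and hence \eqref{equ:incr}.

Summing over the modes, $\E\nm{\bz(t)-\bz(s)}_{\HH^{-9/2}}^2\le C\tau^{3/2}$. The noise is a Wiener process in $\HH^{-9/2}$ whose covariance has uniformly bounded trace, and $\E\nm{\bu(0)}^2_{\HH^{-9/2}}\le C$. Tightness follows from Kolmogorov's criterion and the compact embedding $\HH^{-9/2}\subset\mathbb{X}$.
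\end{proof}

\section{Proof of Theorem~\ref{the:exist}: Existence of an Energy Solution}

\begin{proposition}\label{pro:limit}
Let $n_i\to\infty$ and $0\le\varepsilon_i\to\lambda_e$. Let $\bu^i$ be the stationary solution of \eqref{equ:galerkin} with $n=n_i$ and with $\varepsilon_i$ in place of $\lambda_e$. Every limit point of the laws of $\bu^i$ is the law of a stationary energy solution with marginal $\mu$.
\end{proposition}

\begin{proof}
Along a subsequence, $(\bu^i,W)$ converges in law on $\mathcal{X}\times\mathcal{X}$ to a pair, which we denote by $(\bu,W)$. Independence of the increments of $W$ from the past of the pair is preserved in the limit. So $W$ is a Wiener process for the augmented filtration generated by $(\bu,W)$. The process $\bu$ is stationary, and its marginal is $\mu$ because $\rho^{(n)}\to\rho$.

Let $\bX$ be a cylinder field of level $N$. By \eqref{equ:W2} and \eqref{equ:m},
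\begin{equation}\label{equ:deltaM}
\nm{\delta_n\bX-\delta_M\bX}_{L^2(\mu_n)}\le C_{\bX}M^{-1/2},\qquad N\le M\le n\le\infty .
\end{equation}
For finite $M$, the function $\delta_M\bX$ is continuous on $\mathbb{X}$. Replace $\delta_n\bX$ by $\delta_M\bX$ in Proposition~\ref{pro:KV}, let $i\to\infty$ using lower semicontinuity, and then let $M\to\infty$. This gives \eqref{equ:energy}.

For $\bphi\in\V_N$ and $M\ge2N$, the functional
\[
\Psi_M(\bu,W)=\sup_{t\le T}\Big|\ip{\bu(t)-\bu(0)}{\bphi}+\int_0^t\big(\delta_M(\Lambda\bphi)+\gamma\,a_M(\bphi)\big)\dd r-\sqrt2\,\ip{W(t)}{\Lambda^{1/2}\bphi}\Big|
\]
is continuous on $\mathcal{X}\times\mathcal{X}$. By \eqref{equ:galweak}, \eqref{equ:deltaM}, \eqref{equ:time} and the bound on $R_{n,n}$ in \eqref{equ:P1},
\[
\limsup_{i\to\infty}\E\,\Psi_M(\bu^i,W)^2\le C_{\bphi,T}\,M^{-1}.
\]
The same bound then holds for $\E\,\Psi_M(\bu,W)^2$. Since $\delta(\Lambda\bphi)=-\ip{\bH}{\Lambda\bphi}$, letting $M\to\infty$ yields \eqref{equ:weak}.
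\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:exist}]
Propositions~\ref{pro:tight} and~\ref{pro:limit} give a stationary energy solution. If $\nu=f\mu$ with $f$ bounded, multiply the underlying probability measure by $f(\bu(0))$. This factor is bounded and $\mathscr{G}_0$-measurable, so $W$ remains a Wiener process and conditions (1)--(3) are preserved.
\end{proof}

\section{Proof of Theorem~\ref{the:unique}: Uniqueness in Law}

Write $\nm{\bX}_\mu^2=\E_\mu\nm{\bX}^2$. Let $\mathcal{W}$ be the space of all $G\in L^\infty(\mu)$ for which there is an $\LL^2$-valued map $DG$ with $\nm{\Lambda^{1/2}DG}_\mu<\infty$ and
\begin{equation}\label{equ:weakD}
\E_\mu[G\,\delta\bX]=\E_\mu\ip{DG}{\bX}\quad\text{for all cylinder fields }\bX .
\end{equation}
We do not assume that cylinder functions are dense in $\mathcal{W}$. For $\lambda>0$ and $f\in L^\infty(\mu)$, we say that $G\in\mathcal{W}$ solves the \emph{resolvent equation with datum $f$} if
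\begin{equation}\label{equ:res}
\lambda\,\E_\mu[FG]+\E_\mu\ip{\Lambda DF}{DG}+\gamma\lim_{M\to\infty}\E_\mu[G\,a_M(DF)]=\E_\mu[Ff]
\end{equation}
for every $N$ and every $F\in C_c^\infty(\V_N)$. The limit exists by \eqref{equ:P2} and \eqref{equ:P3}.

\begin{lemma}\label{lem:laplace}
Let $\bu$ be an energy solution, let $s\ge0$ and $\lambda>0$, and let $\zeta$ be bounded and $\mathscr{G}_s$-measurable. Define $f,G\in L^\infty(\mu)$ by
\[
\E_\mu[f\Phi]=\E[\zeta\,\Phi(\bu(s))],\qquad \E_\mu[G\Phi]=\int_0^\infty e^{-\lambda t}\,\E[\zeta\,\Phi(\bu(s+t))]\dd t,\qquad \Phi\in L^1(\mu).
\]
Then $G$ belongs to $\mathcal{W}$ and solves \eqref{equ:res}.
\end{lemma}

\begin{proof}
Both functions are well defined and bounded by condition (1). By Fubini's theorem,
\begin{equation}\label{equ:fubini}
\E_\mu[G\Phi]=\lambda\int_0^\infty e^{-\lambda t}\,\E\Big[\zeta\int_s^{s+t}\Phi\dd r\Big]\dd t .
\end{equation}
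Taking $\Phi=\delta\bX$ and using \eqref{equ:energy}, we get $|\E_\mu[G\,\delta\bX]|\le C\nm{\Lambda^{-1/2}\bX}_\mu$. The Riesz representation theorem shows that $G\in\mathcal{W}$.

Let $F\in C_c^\infty(\V_N)$. Put $\bA^M(t)=\int_0^t\Pi_N(\bu_M\times\Delta\bu_M)\dd r$, and let $\bA$ be its limit. By \eqref{equ:weak}, the process $\by^M=\bu_N+\gamma(\bA-\bA^M)$ is a continuous semimartingale with
\[
\mathrm{d}\by^M=\Lambda\Pi_N\bH\dd t-\gamma\dd\bA^M+\sqrt{2\Lambda}\,\Pi_N\dd W .
\]
Apply It\^o's formula to $F(\by^M)$, multiply by $\zeta$ and take expectations. Then replace $\by^M$ by $\bu_N$ in the arguments of $F$, $DF$ and $D^2F$. On a bounded time interval, $\sup\nm{\by^M-\bu_N}$ is $O(M^{-1}(\log M)^4)$ in $L^2(\Omega)$ by Lemma~\ref{lem:time}. The total variation of $\bA^M$ is $O(\sqrt{\log M})$ in $L^2(\Omega)$ by Lemma~\ref{lem:prec}(1). The error of the replacement therefore tends to zero, and
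\[
\E\big[\zeta\big(F(\bu(s+t))-F(\bu(s))\big)\big]=-\lim_{M\to\infty}\E\Big[\zeta\int_s^{s+t}\big(\delta(\Lambda DF)+\gamma\,a_M(DF)\big)\dd r\Big].
\]
By Lemma~\ref{lem:time}, the expectation on the right is bounded by $C(1+t)$ uniformly in $M$. Integrating against $\lambda e^{-\lambda t}\dd t$ and using \eqref{equ:fubini} and \eqref{equ:weakD} gives \eqref{equ:res}.
\end{proof}

The main step of the paper is the following.

\begin{proposition}\label{pro:key}
If $G\in\mathcal{W}$ solves \eqref{equ:res} with $f=0$, then $G=0$.
\end{proposition}

We fix such a $G$, normalised so that $|G|\le1$, and write $\bg=DG$. In the next three lemmas constants may depend on $G$, but not on the large integer $j$. Set
\[
N=2^j,\qquad \ell=\ell_j=\lceil\sqrt j\,\rceil,\qquad M=2^\ell N .
\]
Let $\vartheta$ be the function on $[0,\infty)$ which equals $1$ on $[0,1]$, equals $0$ on $[2,\infty)$ and is affine in between. For $K\ge1$ define
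\[
\chi=\vartheta\Big(\frac{\nm{\bu_N}_\infty}{Kj}\Big)\,\vartheta\Big(\frac{\nm{\Pi_{N/2,N}\bu}_\infty}{K\sqrt j}\Big),\qquad \mathcal{O}=\{\bv\in\V_N:\nm{\bv}_\infty<3Kj\}.
\]
By \eqref{equ:gauss}, $\mu_0(\chi\ne1)\le CN^2e^{-cK^2j}$. We fix $K$ so large that
\begin{equation}\label{equ:bad}
\mu(\chi\ne1)\le CN^{-6}.
\end{equation}
On $\{\bu_N\in\mathcal{O}\}$ we have $m_N\le Cj$, so \eqref{equ:compare} applies there. In particular, the law of $\bu_N$ under $\mu$ has a Lebesgue density bounded above and below on $\mathcal{O}$. Moreover, if $\bh$ is an $\LL^2$-valued function of $\bu_N$ vanishing outside $\mathcal{O}$, then \eqref{equ:compare} and \eqref{equ:gauss} give
\begin{equation}\label{equ:middle}
\nm{\Pi_{N,M}\bu\times\bh}_\mu\le C\sqrt\ell\,\nm{\bh}_\mu .
\end{equation}

We first remove the modes above $M$.

\begin{lemma}\label{lem:high}
For every $F\in W^{1,2}(\V_N)$ with compact support in $\mathcal{O}$,
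\begin{equation}\label{equ:high}
\Big|\lambda\,\E_\mu[FG]+\E_\mu\ip{\Lambda DF}{\bg}+\gamma\,\E_\mu\ip{\bu_M\times DF}{\Pi_M\bg}\Big|\le C\,2^{-\ell/2}j^5\,\nm{DF}_\mu .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{equ:middle} and the bounds on the density of $\bu_N$, both sides are continuous on $W_0^{1,2}(\mathcal{O})$. We may thus assume that $F\in C_c^\infty(\mathcal{O})$. Let $\bh=DF$, and let $\bX_i$ be the field of Lemma~\ref{lem:prec}(3) for the pair $(2^iM,2^{i+1}M)$. By \eqref{equ:P1}, \eqref{equ:P2} and \eqref{equ:weakD},
\[
\lim_{M'\to\infty}\E_\mu[G\,a_{M'}(\bh)]=\E_\mu\ip{\bJ_M}{\bg}-\E_\mu[G R_{M,\infty}]+\sum_{i\ge0}\Big(\E_\mu\ip{\bX_i}{\bg}-\E_\mu\big[G\ip{\bX_i}{\bb}\big]\Big).
\]
All integrands vanish unless $\bu_N\in\mathcal{O}$. Conditioning on $\bu_N$ and using \eqref{equ:compare}, \eqref{equ:P1} and \eqref{equ:P3}, we obtain
\[
\E_\mu|R_{M,\infty}|\le C2^{-\ell/2}j^5\nm{\bh}_\mu,\qquad \nm{\bX_i}_\mu+\E_\mu|\ip{\bX_i}{\bb}|\le C2^{-\ell-i}(j+i)^4\nm{\bh}_\mu .
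\]
Since $\ip{\bJ_M}{\bg}=\ip{\bu_M\times\bh}{\Pi_M\bg}$, the claim follows from \eqref{equ:res}.
\end{proof}

Next we construct the test function. Conditional expectation under $\mu$ does not commute with the gradient, but the error decays like a power of $N$.

\begin{lemma}\label{lem:test}
Let $G_N=\E_\mu^NG$ and $\bar\bg=\E_\mu^N\bg$. For large $j$, the function $F=\chi G_N$ belongs to $W^{1,2}(\V_N)$, has compact support in $\mathcal{O}$, and satisfies
\begin{equation}\label{equ:test}
DF=\chi\,\Pi_N\bar\bg+\bet,\qquad \nm{\Lambda^{1/2}\bet}_\mu\le CN^{-1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $L\ge N$. Apply \eqref{equ:weakD} to compactly supported fields on $\V_L$ and write $\mu=\rho\mu_0$. This shows that $\E_0^L[G\rho]$ lies in the Gaussian Sobolev space $W^{1,1}$ on $\V_L$. By \eqref{equ:ibp}, so does $\rho_L$, and
\begin{equation}\label{equ:grads}
D\,\E_0^L[G\rho]=\E_0^L\big[\rho\,\Pi_L(\bg-G\bb)\big],\qquad D\rho_L=-\E_0^L[\rho\,\Pi_L\bb].
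\end{equation}
Now $G_N=\E_0^N[G\rho]/\rho_N$, where $|G_N|\le1$ and $\rho_N$ is locally bounded below. The quotient rule gives $G_N\in W^{1,1}_{\rm loc}(\V_N)$ and
\[
DG_N=\Pi_N\bar\bg-\bz,\qquad \bz=\E_\mu^N\big[(G-G_N)\Pi_N\bb\big].
\]
To estimate $\bz$, define
\[
Y=\nm{\Pi_N\bb}+N\nm{Q^{-1/2}\Pi_N^\perp\bb},\qquad \alpha=\E_\mu^N|G-G_N|,\qquad \beta=\E_\mu^N\big[|G-G_N|\,Y\big],
\]
so that $\nm{\bz}\le\beta$. We have $Y\le C\sum_{i\ge0}2^{-i}\nm{\Pi_{2^iN}\bb}$. By \eqref{equ:W3}, \eqref{equ:m} and \eqref{equ:compare}, it follows that $\E_\mu^NY^8\le Cj^{32}$ on $\mathcal{O}$. Hence $\beta$ is finite there, and
\begin{equation}\label{equ:beta}
\beta\le N^{1/2}\alpha+2\,\E_\mu^N\big[Y\mathbf{1}_{Y>N^{1/2}}\big]\le N^{1/2}\alpha+CN^{-3}.
\end{equation}

For almost every fixed $\bu_N$, consider $\E_0^L[(G-G_N)\rho]$ as a function of $\Pi_{N,L}\bu$. It has Gaussian mean zero, and by \eqref{equ:grads} its gradient is $\E_0^L[\rho\,\Pi_{N,L}(\bg-(G-G_N)\bb)]$. Apply \eqref{equ:pisier}, let $L\to\infty$, and divide by $\rho_N$. With $\Lambda_N=\lambda_r+\lambda_eN^2$ and $\Gamma=\E_\mu^N\nm{\Lambda^{1/2}\bg}$, this gives
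\begin{equation}\label{equ:alpha}
\alpha\le C\,\E_\mu^N\nm{Q^{-1/2}\Pi_N^\perp\bg}+CN^{-1}\beta\le CN^{-1}\Lambda_N^{-1/2}\,\Gamma+CN^{-1}\beta .
\end{equation}
Insert \eqref{equ:alpha} in \eqref{equ:beta} and absorb the term $CN^{-1/2}\beta$. Since $\Lambda_N\le CN^2$, we find on $\mathcal{O}$ that
\[
\nm{\Lambda^{1/2}\bz}\le\Lambda_N^{1/2}\beta\le CN^{-1/2}(\Gamma+1).
\]
Note that $\Gamma$ is bounded in $L^2(\mu)$ uniformly in $j$.

Finally, $\nm{\bv}_\infty\le CN\nm{\bv}$ on $\V_N$, so $\chi$ is Lipschitz with $\nm{D\chi}\le CN$. Also $D\chi=0$ almost everywhere on $\{\chi=1\}$. By \eqref{equ:bad}, $\nm{\Lambda^{1/2}D\chi}_\mu\le CN^{-1}$. The lemma follows with $\bet=G_ND\chi-\chi\bz$.
\end{proof}

It remains to estimate the flux. Define the shell energies $e_i=\nm{\Pi_{2^{i-1},2^i}\,\bg}_\mu^2$, which are summable, and put
\[
\theta_j=j\,(e_j+e_{j+1})+\ell_j\sum_{i=j}^{j+\ell_j}e_i .
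\]

\begin{lemma}\label{lem:flux}
For $F$ as in Lemma~\ref{lem:test},
\[
\big|\E_\mu\ip{\bu_M\times DF}{\Pi_M\bg}\big|\le C\big(\theta_j+\theta_j^{1/2}+jN^{-1/2}\big).
\]
Moreover, $\liminf_{j\to\infty}\theta_j=0$.
\end{lemma}

\begin{proof}
Let $\bh=DF$, so that $\nm{\bh}_\mu\le C$. Split $\bu_M=\bu_N+\bw$ with $\bw=\Pi_{N,M}\bu$, and call the two resulting terms $I_1$ and $I_2$.

The field $\bu_N\times\bh$ is a function of $\bu_N$ with values in $\V_{2N}$. Hence $I_1=\E_\mu\ip{\bu_N\times\bh}{\Pi_{2N}\bar\bg}$. We insert \eqref{equ:test}. The contribution of $\bet$ is at most $CjN^{-1/2}$. In the other contribution we use two cancellations. The first is $\ip{\bu_N\times\Pi_N\bar\bg}{\Pi_N\bar\bg}=0$. The second is that $\bu_{N/2}\times\Pi_{N/2}\bar\bg$ lies in $\V_N$. What is left is
\[
\E_\mu\Big[\chi\,\big\langle\bu_N\times\Pi_{N/2,N}\bar\bg+\Pi_{N/2,N}\bu\times\Pi_{N/2}\bar\bg,\ \Pi_{N,2N}\bar\bg\big\rangle\Big].
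\]
On the support of $\chi$ we have $\nm{\bu_N}_\infty\le2Kj$ and $\nm{\Pi_{N/2,N}\bu}_\infty\le2K\sqrt j$. By the Cauchy--Schwarz and Jensen inequalities,
\[
|I_1|\le Cj\,(e_je_{j+1})^{1/2}+C(j\,e_{j+1})^{1/2}+CjN^{-1/2}.
\]

For $I_2$, note that $\bw\times\Pi_{N/2}\bh$ has no frequency with $|k|\le N/2$. Thus
\[
I_2=\E_\mu\ip{\bw\times\Pi_{N/2}\bh}{\Pi_{N/2,M}\bg}+\E_\mu\ip{\bw\times\Pi_{N/2,N}\bh}{\Pi_M\bg}.
\]
By \eqref{equ:test}, $\nm{\Pi_{N/2,N}\bh}_\mu\le e_j^{1/2}+CN^{-1/2}$. Therefore \eqref{equ:middle} yields
\[
|I_2|\le C\sqrt\ell\,\Big(\sum_{i=j}^{j+\ell}e_i\Big)^{1/2}+C\sqrt\ell\,\big(e_j^{1/2}+N^{-1/2}\big).
\]
This proves the first claim.

For each $i$, there are at most $C\sqrt i$ indices $j$ with $j\le i\le j+\ell_j$, and each of them has $\ell_j/j\le C/\sqrt i$. Consequently,
\[
\sum_j\frac{\theta_j}{j}\le C\sum_ie_i<\infty .
\]
Since $\sum_j1/j=\infty$, we must have $\liminf_j\theta_j=0$.
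\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:key}]
Use $F=\chi G_N$ in \eqref{equ:high}. By martingale convergence and \eqref{equ:bad}, we have $\E_\mu[FG]=\E_\mu[\chi G_N^2]\to\E_\mu G^2$ as $j\to\infty$. By \eqref{equ:test},
\[
\E_\mu\ip{\Lambda DF}{\bg}=\E_\mu\big[\chi\nm{\Lambda^{1/2}\Pi_N\bar\bg}^2\big]+\E_\mu\ip{\Lambda^{1/2}\bet}{\Lambda^{1/2}\bg}\ge-CN^{-1/2}.
\]
The right-hand side of \eqref{equ:high} tends to zero because $\ell\ge\sqrt j$. By Lemma~\ref{lem:flux}, the flux term tends to zero along a subsequence. Hence $\lambda\,\E_\mu G^2\le0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:unique}]
Fix a stationary energy solution $\bv$ with marginal $\mu$, and define $P_t\Phi(\bv(0))=\E[\Phi(\bv(t))\,|\,\bv(0)]$ for $\Phi\in L^\infty(\mu)$. Let $\bu$ be any energy solution, and let $s,\zeta,f$ be as in Lemma~\ref{lem:laplace}.

Apply that lemma to $(\bu,s,\zeta)$ and to $(\bv,0,f(\bv(0)))$. For every $\lambda>0$, this gives two solutions of \eqref{equ:res} with the same datum $f$. They coincide by Proposition~\ref{pro:key}. If $\Phi$ is bounded and continuous, uniqueness of Laplace transforms and continuity of paths give
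\[
\E[\zeta\,\Phi(\bu(s+t))]=\E[f(\bv(0))\Phi(\bv(t))]=\E_\mu[f\,P_t\Phi]=\E[\zeta\,P_t\Phi(\bu(s))].
\]
By a monotone class argument and condition (1), this extends to all $\Phi\in L^\infty(\mu)$. Thus $\bu$ is a Markov process with transition operators $P_t$. Taking $\bu=\bv$ shows that these form a semigroup. The finite-dimensional distributions of $\bu$, and hence its law on $\mathcal{X}$, are determined by its initial law.
\end{proof}

Together with Propositions~\ref{pro:tight} and~\ref{pro:limit}, this shows that
\begin{equation}\label{equ:statconv}
\text{the stationary Galerkin laws converge weakly to }\PP_\mu\text{ as }n\to\infty\text{ and }\varepsilon\to\lambda_e .
\end{equation}

\section{Proof of Theorem~\ref{the:invariant}: The Invariant Measure}

Invariance of $\mu$ follows from the existence of the stationary solution. For convergence we use a weak Poincar\'e inequality, in the sense of R\"ockner and Wang \cite{RW01}, which is uniform in the cut-off.

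\begin{lemma}\label{lem:wpi}
For $n<\infty$, $R>0$ and bounded $\Phi\in C^1(\V_n)$,
\[
\Var_{\mu_n}\Phi\le Ce^{3R}\,\E_{\mu_n}\nm{D\Phi}^2+CR^{-1}\sup|\Phi|^2 .
\]
\end{lemma}

\begin{proof}
Let $\bu,\bu'$ be independent with law $\mu_0$, and put $\bu^\theta=\bu\cos\theta+\bu'\sin\theta$. For each $\theta$, the fields $\bu^\theta$ and $\partial_\theta\bu^\theta$ are again independent with law $\mu_0$. The map $\theta\mapsto V_n(\bu^\theta)$ is a trigonometric polynomial of degree at most four. Hence $V^*=\sup_\theta|V_n(\bu^\theta)|\le C\int_0^{2\pi}|V_n(\bu^\theta)|\dd\theta$, and $\E(V^*)^2\le C$. Write
\[
2\Var_{\mu_n}\Phi=\E\big[(\Phi(\bu)-\Phi(\bu'))^2\rho^{(n)}(\bu)\rho^{(n)}(\bu')\big].
\]
The event $\{V^*>R\}$ contributes at most $CR^{-1}\sup|\Phi|^2$, by the Cauchy--Schwarz and Chebyshev inequalities. On its complement, $\rho^{(n)}(\bu)\rho^{(n)}(\bu')\le Ce^{3R}\rho^{(n)}(\bu^\theta)$ for all $\theta$. The complement therefore contributes at most
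\[
Ce^{3R}\int_0^{\pi/2}\E\big[\ip{D\Phi(\bu^\theta)}{\partial_\theta\bu^\theta}^2\rho^{(n)}(\bu^\theta)\big]\dd\theta\le Ce^{3R}\,\E_{\mu_n}\nm{Q^{-1/2}D\Phi}^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:invariant}]
(1) Let $P^n_t$ be the semigroup of \eqref{equ:galerkin}, and let $\Phi$ be a bounded cylinder function of level $n$. By interior parabolic regularity, $P_t^n\Phi$ is smooth for $t>0$. It\^o's formula for the bounded martingale $s\mapsto P^n_{t-s}\Phi(\bu(s))$ gives
\[
\Var_{\mu_n}P_t^n\Phi+2\int_0^t\E_{\mu_n}\nm{\Lambda^{1/2}DP_s^n\Phi}^2\dd s=\Var_{\mu_n}\Phi .
\]
The variance is thus non-increasing. Averaging Lemma~\ref{lem:wpi} over $s\in[0,t]$ and choosing $R=\frac14\log t$, we get for $t\ge2$
\[
\Var_{\mu_n}P_t^n\Phi\le C\big(e^{3R}t^{-1}+R^{-1}\big)\sup|\Phi|^2\le\frac{C}{\log t}\sup|\Phi|^2 .
\]
By \eqref{equ:statconv}, for bounded cylinder functions $f$ and $\Phi$,
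\[
\big|\E_\mu[f\,P_t\Phi]-\E_\mu f\;\E_\mu\Phi\big|\le C(\log t)^{-1/2}\nm{f}_{L^2(\mu)}\sup|\Phi| .
\]
By approximation, this holds for all $f\in L^2(\mu)$ and all bounded Borel $\Phi$. Convergence for $f\in L^1(\mu)$ follows by density.

(2) Let $M=\lceil1/t\rceil$ with $t$ small. In \eqref{equ:weak}, replacing the limit by $\int_0^ta_M(\bphi)\dd r$ costs $o(t)$ in $L^2(\Omega)$, by Lemma~\ref{lem:time}. The bound \eqref{equ:incr} passes to the limit and gives $\nm{\Phi(\bu(r))-\Phi(\bu(0))}_{L^{4/3}(\Omega)}\le Cr^{1/2}$. By Lemma~\ref{lem:prec}(1), replacing $\Phi(\bu(0))$ by $\Phi(\bu(r))$ inside the time integrals costs $O(t^{3/2}\sqrt{\log M})$. By stationarity,
\[
\frac1t\,\E\big[\Phi(\bu(0))\ip{\bu(t)-\bu(0)}{\bphi}\big]=-\E_\mu\big[\Phi\,\big(\delta(\Lambda\bphi)+\gamma\,a_M(\bphi)\big)\big]+o(1).
\]
Now \eqref{equ:short} follows from \eqref{equ:ibp} and \eqref{equ:P1}.

Let $\bi_1,\bi_2,\bi_3$ be the standard basis of $\R^3$. Choose $\bphi=\cos(kx_1)\bi_1$, $\bpsi=\cos(kx_1)\bi_2$ and $\Phi=\ip{\bu}{\bpsi}\ip{\bu}{\bi_3}$. Then, as $k\to\infty$,
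\[
\E_\mu\ip{\bu\times\bphi}{D\Phi}=\E_\mu\big[\ip{\bu}{\bi_3}\ip{\bu}{\cos^2(kx_1)\bi_3}\big]-\E_\mu\ip{\bu}{\bpsi}^2\longrightarrow\tfrac12\,\E_\mu\ip{\bu}{\bi_3}^2>0,
\]
because the Fourier coefficients of $\bu$ tend to zero in $L^2(\mu)$. The measure $\mu$ does not depend on $\gamma$, so \eqref{equ:short} recovers $\gamma$ from $\PP_\mu$. By Proposition~\ref{pro:galerkin} and \eqref{equ:statconv}, time reversal changes $\gamma$ into $-\gamma$. Hence $\PP_\mu$ is reversible only if $\gamma=0$.
\end{proof}

\section{Relationship between the Stochastic LLBar and LLB Equations}

\begin{proof}[Proof of Theorem~\ref{the:limit}]
(1) Write $\nu=f\mu$ and fix $\epsilon>0$. Choose a bounded cylinder function $\tilde f\ge0$ with $\nm{f-\tilde f}_{L^1(\mu)}<\epsilon$. Let $\PP^{n,\varepsilon}$ be the stationary Galerkin law. By \eqref{equ:statconv},
\[
\tilde f(\bu(0))\,\PP^{n,\varepsilon}\longrightarrow\tilde f(\bu(0))\,\PP_\mu\quad\text{weakly}.
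\]
The limit is within $\epsilon$ of $\PP_\nu^{\lambda_e}$ in total variation. For large $n$, the measures $\tilde f(\bu(0))\PP^{n,\varepsilon}$ and $\PP_\nu^{n,\varepsilon}$ arise from the same Markov kernel. Their distance in total variation is therefore at most
\[
\nm{\tilde f\rho^{(n)}-f\rho}_{L^1(\mu_0)}\le\epsilon+o(1).
\]
Since $\epsilon$ is arbitrary, the claim follows.

(2) Let $\varepsilon_i\to0^+$. By (1), applied with $\lambda_e=\varepsilon_i$, there is $n_i\ge i$ such that $\PP_\nu^{n_i,\varepsilon_i}$ is within $1/i$ of $\PP_\nu^{\varepsilon_i}$ in the Prokhorov metric. By (1) again, now with $\lambda_e=0$, the laws $\PP_\nu^{n_i,\varepsilon_i}$ converge to $\PP_\nu^0$. Hence $\PP_\nu^{\varepsilon_i}\to\PP_\nu^0$.
\end{proof}

\end{document}
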